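\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\pcrit}{p_\mathsf{c}}
\newcommand{\qfrac}{q_\mathsf{f}}
\newcommand{\pE}{p_\mathsf{E}}
\newcommand{\pEnew}{\tilde{p}_\mathsf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Beyond the second Kahn--Kalai conjecture]{Beyond the second Kahn--Kalai conjecture:\\ local logarithms and invariant covers}
\author{Claude}
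\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pcrit(H)$ be the density at which $G(n,p)$ contains a copy of the graph $H$ with probability $1/2$. Mossel, Niles-Weed, Sun and Zadik (2022) showed that $\pcrit(H)\lesssim\pEnew(H)\log e(H)$, where $\pEnew(H)$ is a modification of the subgraph expectation threshold $\pE(H)$. The second Kahn--Kalai conjecture, recently proved by OpenAI, is the same bound with $\pE(H)$.

We prove two statements, each of which implies that conjecture. First, each subgraph need only pay the logarithm of its own size: $\pcrit(H)\lesssim\max_{J\subseteq H}p_1(J)\log(2e(J))$, where $p_1(J)$ is the first moment threshold of $J$. Second, $\pEnew(H)\lesssim\pE(H)$, as conjectured by Dubroff, Kahn and Park. Both follow from a theorem on arbitrary increasing families with a group of symmetries. It shows in particular that the fractional expectation threshold is attained, up to a universal constant, by an integral cover that is invariant under the group. This answers a question of Kahn and Kalai (2007).
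\end{abstract}

\maketitle

\section{Introduction}

How well do expected subgraph counts predict when the Erd\H{o}s--R\'enyi graph $G(n,p)$ contains a prescribed graph $H\subseteq K_n$?\footnote{The graph $H$ may vary with $n$. Graphs are identified with their edge sets, and $H$ and its subgraphs $J$ are nonempty. Logarithms are to base two.} Let $\pcrit(H)$ be the least $p$ at which a copy of $H$ is present with probability at least $1/2$. Write $M_{J,H}$ for the number of copies of $J$ in $H$, and put $M_J=M_{J,K_n}$. The expected number of copies of $J$ in $G(n,p)$ equals $1/2$ at the density
\[
p_1(J)=(2M_J)^{-1/e(J)}\,.
\]
The \emph{subgraph expectation threshold} of Kahn and Kalai \cite{KK}, and its modification by Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}, are
\begin{equation}\label{e:def}
\pE(H)=\max_{J\subseteq H}p_1(J)\,,\qquad
\pEnew(H)=\max_{J\subseteq H}\bigg(\frac{M_{J,H}}{2M_J}\bigg)^{1/e(J)}\,.
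\end{equation}
Markov's inequality gives $\pE(H)\le\pEnew(H)\le\pcrit(H)$. The main theorem of \cite{MNSZ} is the converse bound $\pcrit(H)\lesssim\pEnew(H)\log(2e(H))$. The ``second Kahn--Kalai conjecture'' is the stronger bound
\begin{equation}\label{e:KK2}
\pcrit(H)\lesssim\pE(H)\log(2e(H))\,,
\end{equation}
and it was proved recently by OpenAI \cite{OAI1}.

Two questions remain. The first is whether the full factor $\log(2e(H))$ must be paid when $\pE(H)$ is determined by a small subgraph. The second is whether the two thresholds in \eqref{e:def} can really differ.

\begin{conjecture*}[{\cite[Conjecture~1.6]{DKP}}]
There is a universal constant $K$ with $\pEnew(H)\le K\pE(H)$ for all $H$.
\end{conjecture*}

\subsection{Main results}

We settle both questions. In the statements below, $K$ and $L$ are universal constants, and a density larger than one is read as one.

\begin{theorem}\label{thm:local}
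For every $H\subseteq K_n$,
\[
\pcrit(H)\le L\max_{J\subseteq H}\,p_1(J)\log(2e(J))\,.
\]
More generally, if $0<\epsilon\le1/2$ and $p\ge L\max_{J\subseteq H}p_1(J)\log(e(J)/\epsilon)$, then $G(n,p)$ contains a copy of $H$ with probability at least $1-\epsilon$.
\end{theorem}

\begin{theorem}\label{thm:DKP}
For every $H\subseteq K_n$ we have $\pEnew(H)\le K\pE(H)$.
\end{theorem}

Theorem~\ref{thm:local} contains \eqref{e:KK2}, and can improve on it by the whole logarithmic factor. For a simple example, let $H$ be the disjoint union of $K_4$ and a cycle of length $n-4$. Then $\pE(H)\asymp n^{-2/3}$, while $p_1(J)=O(n^{-5/6})$ once $e(J)\ge12$. So Theorem~\ref{thm:local} gives the correct order $n^{-2/3}$, and \eqref{e:KK2} gives $n^{-2/3}\log n$.

No increasing function of $e(J)$ of smaller order can replace $\log(2e(J))$, because a perfect matching has $\pE\asymp1/n$ and $\pcrit\asymp(\log n)/n$ \cite{ER}. The theorem does not, however, determine $\pcrit(H)$ up to a constant for every $H$. For example, it is not sharp for triangle factors \cite{JKV}.

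Both theorems are cases of a result about set systems. Let $X$ be a finite set, and let $X_p$ contain each element independently with probability $p$. Let $\cF\subseteq2^X$ be an increasing family with $\cF\ne\emptyset$ and $\emptyset\notin\cF$, invariant under a group $\Gamma$ of permutations of $X$.

A \emph{cover} of $\cF$ is a family $\cG$ of nonempty sets such that every member of $\cF$ contains a member of $\cG$. Its \emph{cost} at $q$ is $\sum_{S\in\cG}q^{|S|}$. A \emph{fractional cover} is a function $g:2^X\to[0,\infty)$ with $\sum_{S\subseteq H}g(S)\ge1$ for all $H\in\cF$, and its cost is $\sum_Sg(S)q^{|S|}$. Let $q_\Gamma(\cF)$, $q(\cF)$ and $\qfrac(\cF)$ be the largest $q$ at which cost at most $1/2$ is achieved by a $\Gamma$-invariant cover, a cover, and a fractional cover respectively. Clearly $q_\Gamma(\cF)\le q(\cF)\le\qfrac(\cF)$.

\begin{theorem}\label{thm:general}
Let $\cF$ and $\Gamma$ be as above.
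\begin{enumerate}[\upshape(a)]
\item We have $\qfrac(\cF)\le Kq_\Gamma(\cF)$.
\item Let $0<\epsilon\le1/2$ and $p>0$. If every $\Gamma$-invariant cover $\cG$ of $\cF$ satisfies
\[
\sum_{S\in\cG}\bigg(\frac{p}{\log(|S|/\epsilon)}\bigg)^{|S|}>\frac12\,,
\]
then $\PP(X_{Lp}\in\cF)\ge1-\epsilon$.
\end{enumerate}
\end{theorem}

In particular, Theorems~\ref{thm:local} and~\ref{thm:DKP} also hold for hypergraphs and directed graphs. We have not tried to optimize the constants, which are very large.

\subsection{Comparison with previous work}

Dubroff, Kahn and Park \cite{DKP} proved $\pEnew(H)\lesssim\pE(H)\log^2n$. They proved their conjecture when $\pE(H)<1/(3n)$, and in \cite{DKP2} they bounded the terms of \eqref{e:def} in which $J$ is a clique, a cycle or a tree of bounded degree. Tran \cite{Tran} reduced the general loss to $\log(2e(H))$. He also removed it for trees, and for graphs whose average degree is at least the logarithm of the maximum degree. The proof of \eqref{e:KK2} in \cite{OAI1} bypasses $\pEnew(H)$. To our knowledge, Tran's was the best general comparison of the two thresholds. Theorem~\ref{thm:DKP} removes the loss altogether, and with \cite{MNSZ} it gives another proof of \eqref{e:KK2}.

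Kahn and Kalai asked whether $q(\cF)\lesssim q_\Gamma(\cF)$, first for graph containment and then for every $\cF$ with its full automorphism group \cite[Questions~3 and~4 of the arXiv version]{KK}. Theorem~\ref{thm:general}(a) answers both questions affirmatively. For the trivial group it is Talagrand's conjecture $\qfrac\lesssim q$ \cite{Tal}, which was proved by OpenAI \cite{OAI2} after partial results including \cite{Park,FW}. That theorem says nothing about the symmetry of the cover, and we do not use it.

Theorem~\ref{thm:general}(b) refines the theorem of Park and Pham \cite{PP}, its fractional predecessor \cite{FKNP}, and the $\epsilon$-dependent form due to Bell \cite{Bell}. In those results every set is charged the logarithm of the largest size of a minimal member of $\cF$.

Our proofs borrow several ideas. Conditioning on a core to make the remainder spread goes back to \cite{ALWZ}, and chains of cores appear in \cite{Tran}. The count of minimal fragments in Lemma~\ref{lem:one} is that of \cite{PP}. The passage from a multiscale selector estimate to fractional covers in \S\ref{ss:proofa} follows \cite{OAI2}; see also Pham \cite{Pham} for this use of selector processes. Lemma~\ref{lem:reduce} adapts the tree reduction of \cite{OAI1}, which rests on the resampling argument of \cite{MNSZ2}, so that different levels shrink at different speeds. The main new ingredient is Lemma~\ref{lem:selector}, a selector estimate in which the cover is built without reference to a random sample and so keeps all the symmetries.

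\section{Proofs}

\subsection{Basic notations and calculations}

A random subset $A$ of $X$ is \emph{$q$-spread} if $\PP(U\subseteq A)\le q^{|U|}$ for all $U\subseteq X$. For functions $f,h$ on $X$ we write $f(U)=\sum_{x\in U}f(x)$ and $\langle f,h\rangle=\sum_xf(x)h(x)$.

Several times we attach a family $\cC_R$ to each member $R$ of a set on which $\Gamma$ acts, knowing that $\cC_R$ can be taken invariant under the stabilizer of $R$. We then choose it for one $R$ in each orbit and set $\cC_{\gamma R}=\gamma\cC_R$. We call this an \emph{equivariant} choice.

\begin{proof}[Proof of Theorems~\ref{thm:local} and~\ref{thm:DKP} from Theorem~\ref{thm:general}]
Take $X=K_n$, let $\Gamma$ consist of the relabellings of the vertices, and let $\cF$ be the family of graphs containing a copy of $H$. An invariant cover contains some $J\subseteq H$, and hence all $M_J$ copies of $J$. It follows that $q_\Gamma(\cF)\le\pE(H)$. It also follows that the hypothesis of Theorem~\ref{thm:general}(b) holds with $p=2\max_Jp_1(J)\log(e(J)/\epsilon)$, which gives Theorem~\ref{thm:local}.

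As observed in \cite{MNSZ}, weight $1/M_{J,H}$ on each copy of $J$ is a fractional cover, so $\pEnew(H)\le\qfrac(\cF)$. Theorem~\ref{thm:DKP} therefore follows from Theorem~\ref{thm:general}(a).
\end{proof}

\subsection{The one-scale lemma}

Fix $p\in(0,1)$. Let $W_1,W_2,\ldots$ be independent, with $W_r$ distributed as $X_{2^{8r}p}$. Put $V_0=\emptyset$ and $V_r=W_1\cup\dots\cup W_r$. The \emph{delay} of $x\in X$ is
\[
d(x)=\#\{r\ge1:x\notin V_r\}\,.
\]
The delays are bounded, independent and identically distributed. Since $d(x)=j$ forces $x\in W_{j+1}$,
\begin{equation}\label{e:delay}
\E\,2^{-9d(x)}\le\sum_{j\ge0}2^{8(j+1)}p\,2^{-9j}=2^9p\,.
\end{equation}

A \emph{weighting} is a function $w:X\to\mathbb{Z}_{\ge0}$. We write $|w|$ for the size of its support and $\|w\|=w(X)$, so that $|w|\le\|w\|$. We write $v\preceq w$, and call $v$ a \emph{restriction} of $w$, if $v=w\mathbf{1}_U$ for some $U\subseteq X$.

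\begin{lemma}\label{lem:one}
Let $\cA$ be a finite set of weightings, invariant under a group $\Sigma$ of permutations of $X$, and let $\cA_s=\{w\in\cA:|w|=s\}$. At least one of the following holds.
\begin{enumerate}[\upshape(i)]
\item For some $s\ge0$ with $\cA_s\ne\emptyset$, we have $\E\,2^{\min_{w\in\cA_s}\langle w,d\rangle}\le2^{6s}$.
\item There is a $\Sigma$-invariant set $\cC$ of nonzero restrictions of members of $\cA$ such that every $w\in\cA$ has a restriction in $\cC$, and $\sum_{v\in\cC}p^{|v|}2^{-5\|v\|}\le1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $0\in\cA$ then (i) holds, so assume $0\notin\cA$. Fix $s$ with $\cA_s\neq\emptyset$. For an invariant probability measure $\nu$ on $\cA_s$, put $\nu[U]=\nu\{w:U\subseteq\supp w\}$ and
\[
f(w,\nu)=\max_{0\ne v\preceq w}\ \nu[\supp v]\,\binom{s}{|v|}^{-3}p^{-|v|}\,2^{\|v\|}\,.
\]
This is continuous in $\nu$ and $\Sigma$-invariant in $w$. Send $\nu$ to the set of invariant probability measures supported on the minimizers of $f(\cdot,\nu)$ in $\cA_s$. This correspondence has nonempty convex values and a closed graph. By Kakutani's fixed point theorem there is therefore an invariant $\nu_s$ supported on the minimizers of $f(\cdot,\nu_s)$.

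Suppose first that the minimum is at least one for every such $s$. Let $\cC$ consist, for all $s$, of the nonzero restrictions $v$ of members of $\cA_s$ with $p^{|v|}2^{-\|v\|}\le\nu_s[\supp v]\binom{s}{|v|}^{-3}$. This set is invariant and contains a restriction of each $w\in\cA$. We have $\sum_{|U|=u}\nu_s[U]=\binom su$, and the sum of $16^{-\|v\|}$ over all weightings with a given support of size $u$ is $15^{-u}$. Since $\binom su\ge s$ for $s>u\ge1$,
\[
\sum_{v\in\cC}p^{|v|}2^{-5\|v\|}\le\sum_{u\ge1}15^{-u}\sum_{s\ge u}\binom su^{-2}\le\frac{2}{14}\,.
\]
Thus (ii) holds.

Otherwise there is an $s$ such that, with $\nu=\nu_s$,
\begin{equation}\label{e:rare}
\nu[U]\,2^{w(U)}\le\binom{s}{|U|}^3p^{|U|}\qquad\text{whenever }\nu(w)>0\text{ and }\emptyset\ne U\subseteq\supp w\,.
\end{equation}
We prove (i) for this $s$. We will define random variables $\phi_0=0,\phi_1,\ldots$, with $\phi_r$ determined by $W_1,\dots,W_r$. Given $\phi_r$, let
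\[
\cB_r=\Big\{w:\nu(w)>0,\ \sum_{j=1}^rw(X\setminus V_j)\le\phi_r\Big\}\,.
\]
Call a weighting $a$ with $\nu(a)>0$ \emph{$r$-good} if $V_r\cup\supp a$ contains the support of a member of $\cB_r$. Every such $a$ is $0$-good.

Let $r\ge1$ and condition on $W_1,\dots,W_{r-1}$. For each $Z\subseteq X$ for which this is possible, fix $w_Z\in\cB_{r-1}$ with $\supp w_Z\subseteq V_{r-1}\cup Z$. Now reveal $W_r$. For each $(r-1)$-good $a$, choose an inclusion-minimal $U_a\subseteq\supp a$ such that $V_r\cup U_a$ contains the support of a member of $\cB_{r-1}$. Put $Z_a=W_r\cup U_a$. Minimality gives $(\supp w_{Z_a})\setminus V_r=U_a$. Define
\[
\xi_r=\sum_{a\text{ $(r-1)$-good}}\nu(a)\,\mathbf{1}\{U_a\ne\emptyset\}\,2^{w_{Z_a}(U_a)}\,,\qquad\phi_r=\phi_{r-1}+\log(1+2^r\xi_r)\,.
\]
If $2^{w_{Z_a}(U_a)}\le1+2^r\xi_r$, then $w_{Z_a}\in\cB_r$ and $a$ is $r$-good. The remaining $(r-1)$-good weightings have $\nu$-measure at most $\xi_r/(1+2^r\xi_r)\le2^{-r}$. As $\sum_{j\le r}2^{-j}<1$, some $a$ is $r$-good, so $\cB_r\ne\emptyset$ for every $r$. Taking $r$ with $2^{8r}p\ge1$ gives
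\begin{equation}\label{e:phi}
\min_{w\in\cA_s}\langle w,d\rangle\le\phi_r\,.
\end{equation}

It remains to bound $\xi_r$. If $2^{8r}p\ge1$ then $\xi_r=0$. Otherwise, for $U\subseteq Z$ we have $\PP(W_r=Z\setminus U)\le(2^{8r}p)^{-|U|}\PP(W_r=Z)$. Sum over the possible values $(Z,U)$ of $(Z_a,U_a)$ and use \eqref{e:rare}:
\begin{align*}
\E[\xi_r\mid W_1,\dots,W_{r-1}]
&\le\sum_Z\PP(W_r=Z)\sum_{\emptyset\ne U\subseteq\supp w_Z}(2^{8r}p)^{-|U|}\,\nu[U]\,2^{w_Z(U)}\\
&\le\sum_{u\ge1}\binom su^42^{-8ru}\le(1+4^{-r})^{4s}-1\,.
\end{align*}
By Bernoulli's inequality, the conditional expectation of $1+2^r\xi_r$ is at most $(1+4^{-r})^{4s2^r}\le\exp(4s2^{-r})$. Hence $\E\,2^{\phi_r}\le e^{4s}\le2^{6s}$, and (i) follows from \eqref{e:phi}.
\end{proof}

\subsection{The selector lemma}

We next pass from integer weights to arbitrary probability vectors $\lambda$. The support of $\lambda$ is cut into layers, with layer $i$ weighted at scale $20^i$. Each layer absorbs the pieces that obstruct the next one, until Lemma~\ref{lem:one}(i) applies to the next layer. If the layers become too large for the weight they carry, their union is cheap enough to be put in a cover.

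\begin{lemma}\label{lem:selector}
Let $\Lambda$ be a finite, nonempty, $\Gamma$-invariant set of probability vectors on $X$. At least one of the following holds.
\begin{enumerate}[\upshape(i)]
\item We have $\E\min_{\lambda\in\Lambda}\langle\lambda,d\rangle\le80$.
\item There is a $\Gamma$-invariant family $\cG$ of nonempty sets, of cost at most $1/2$ at $2^{-200}p$, such that the support of every $\lambda\in\Lambda$ contains a member of $\cG$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k\ge1$ with $20^k\ge|X|$. Put $w_i^\lambda=\lceil20^i\lambda\rceil$, rounding each coordinate. Then $w_0^\lambda=\mathbf{1}_{\supp\lambda}$ and $\lceil w_{i+1}^\lambda/20\rceil=w_i^\lambda$.

\smallskip\noindent\emph{Records.}
Let $0\le i\le k-1$. A tuple $R=(u_0,\dots,u_i)$ of weightings with disjoint supports \emph{fits} $\lambda$ if $u_j\preceq w_j^\lambda$ for all $j\le i$. It is a \emph{record of level $i$} if it fits some $\lambda\in\Lambda$. Write $\supp R$ for the union of the supports, $|R|=\sum_j|u_j|$ and $\|R\|=\sum_j\|u_j\|$. Call $R$ \emph{live} if
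\[
2|R|\le\|R\|+i\,,
\]
and \emph{dead} otherwise. At level $0$ we have $\|R\|=|R|$, so the only live record of that level is $O=(0)$.

\smallskip\noindent\emph{Moves.}
By downward induction on the level $i$ of $R$, we define a set $\cA_R$ of weightings supported outside $\supp R$, decide whether $R$ is \emph{closed}, and specify the \emph{moves} from $R$. Let
\[
\cA_R=\begin{cases}
\{w_k^\lambda\mathbf{1}_{X\setminus\supp R}:\lambda\in\Lambda,\ R\text{ fits }\lambda\}&\text{if }i=k-1,\\
\{u:(R,u)\text{ is a live closed record reachable by moves from }(R,0)\}&\text{if }i<k-1.
\end{cases}
\]
Call $R$ closed if $\cA_R$ satisfies Lemma~\ref{lem:one}(i), and in that case put $\cC_R=\emptyset$. Otherwise let $\cC_R$ be given by Lemma~\ref{lem:one}(ii) for $\cA_R$ and the stabilizer of $R$ in $\Gamma$, chosen equivariantly. The moves from $R$ lead to
\begin{itemize}
\item the record $(R,0)$, if $i<k-1$;
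\item the records $R^v=(u_0,\dots,u_{i-1},u_i+\lceil v/20\rceil)$, for $v\in\cC_R$.
\end{itemize}
Each $R^v$ is indeed a record. There is a $\lambda$ such that $R$ fits $\lambda$ and $v\preceq w_{i+1}^\lambda$, and $R^v$ fits every such $\lambda$. The whole construction commutes with $\Gamma$.

Give a record of level $i$ the \emph{price} $c(R)=2^{-i}p^{|R|}2^{-100\|R\|}$. A move of the first kind halves the price. Since $\|v\|\le20\|\lceil v/20\rceil\|$, we also have $c(R^v)\le c(R)\,p^{|v|}2^{-5\|v\|}$. So the records one move away from $R$ have total price at most $\frac34c(R)$, and
\begin{equation}\label{e:kraft}
\sum_{R\text{ reachable from }O}c(R)\le4\,.
\end{equation}

\smallskip\noindent\emph{Claim. If $R$ fits $\lambda\in\Lambda$, then from $R$ one can reach a record that fits $\lambda$ and is either dead, or live, closed and of the same level as $R$.}

We use downward induction on the level $i$, and within a level on $|R|$. We may assume that $R$ is live and not closed. If $i=k-1$, some $u\in\cA_R$ is a restriction of $w_{i+1}^\lambda$, by definition. If $i<k-1$, apply the claim to $(R,0)$. Either we reach a dead record and are done, or we again obtain such a $u$. Now $u$ has a restriction $v\in\cC_R$. The record $R^v$ fits $\lambda$ and has larger support, so the claim for $R^v$ gives the claim for $R$.

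\smallskip\noindent\emph{Case 1: $O$ is not closed.}
By the claim, for every $\lambda\in\Lambda$ some dead record reachable from $O$ fits $\lambda$. Let $\cG$ be the invariant family of supports of the dead records reachable from $O$. A dead record of level $i$ has $2|R|\ge\|R\|+i+1$. Its support is therefore nonempty, and
\[
(2^{-200}p)^{|R|}\le p^{|R|}2^{-100(\|R\|+i+1)}\le2^{-100}c(R)\,.
\]
With \eqref{e:kraft} this gives (ii).

\smallskip\noindent\emph{Case 2: $O$ is closed.}
For each closed $R$, fix $s(R)$ as in Lemma~\ref{lem:one}(i), and let
\[
\Phi(R)=\min\{\langle u,d\rangle:u\in\cA_R,\ |u|=s(R)\}\,.
\]
Start from $R_0=O$ and $u_0=0$. For $i=0,\dots,k-1$, let $u_{i+1}$ attain the minimum in $\Phi(R_i)$, and if $i<k-1$ put $R_{i+1}=(R_i,u_{i+1})$. The random records $R_i$ are all live, closed and reachable from $O$. By the definition of $\cA_{R_{k-1}}$, there is a $\lambda\in\Lambda$ such that $u_j\preceq w_j^\lambda$ for all $j\le k$ and the supports of the $u_j$ partition $\supp\lambda$. Hence
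\begin{equation}\label{e:total}
\langle\lambda,d\rangle\le\sum_{j=1}^k20^{-j}\Phi_j\,,\qquad\text{where }\Phi_j=\langle u_j,d\rangle\,.
\end{equation}

We first bound the sizes of the layers. We have $\|R_i\|\le|R_i|+\sum_{j\le i}20^j\lambda(\supp u_j)$. Since $R_i$ is live, this gives $\|R_i\|\le i+2\sum_{j\le i}20^j\lambda(\supp u_j)$. Using $\lambda(X)=1$ and $|u_k|\le|X|\le20^k$, we get the deterministic bounds
\begin{equation}\label{e:sizes}
\sum_{i=0}^{k-1}20^{-i}\|R_i\|\le\frac{20}{361}+\frac{40}{19}\le3\,,\qquad\sum_{j=1}^k20^{-j}|u_j|\le4\,.
\end{equation}

All the layers use the same delays, and we control this dependence by a first moment bound over records. For a fixed closed record $R$ of level $i$, the variable $\Phi(R)$ depends only on the delays outside $\supp R$. So Lemma~\ref{lem:one}(i) and \eqref{e:delay} give
\[
\E\,2^{\Phi(R)-6s(R)-9d(\supp R)-i-109\|R\|}\le(2^9p)^{|R|}\,2^{-i-109\|R\|}\le c(R)\,.
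\]
Sum this over the closed records of level $i$ reachable from $O$. By \eqref{e:kraft}, the expectation is at most $4$ when $R$ is replaced by the random record $R_i$. Since $d(\supp R_i)\le\sum_{j\le i}\Phi_j$, Jensen's inequality yields
\[
\E\Phi_{i+1}\le9\sum_{j=1}^i\E\Phi_j+6\,\E|u_{i+1}|+109\,\E\|R_i\|+i+2\,.
\]
Multiply by $20^{-i-1}$, sum over $0\le i\le k-1$, and use \eqref{e:sizes}. The finite quantity $T=\sum_{j}20^{-j}\E\Phi_j$ then satisfies
\[
T\le\frac9{19}\,T+24+\frac{109\cdot3}{20}+1\,.
\]
Hence $T\le80$, and (i) follows from \eqref{e:total}.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:general}(a)}\label{ss:proofa}

Let $g$ be a fractional cover of cost at most $1/2$ at $Q=\qfrac(\cF)$. Averaging over $\Gamma$, we may take $g$ invariant. Since $g(\emptyset)\le1/2$, each $H\in\cF$ has $t_H=\sum_{\emptyset\ne S\subseteq H}g(S)\ge1/2$. The probability vectors
\[
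\lambda_H=\frac1{t_H}\sum_{\emptyset\ne S\subseteq H}g(S)\,\frac{\mathbf{1}_S}{|S|}\,,\qquad H\in\cF\,,
\]
form an invariant set, and $\supp\lambda_H\subseteq H$. Apply Lemma~\ref{lem:selector} to this set with $p=2^{-2892}Q$.

Suppose that alternative (i) holds. Then with probability at least $1/2$ some $H$ has $\langle\lambda_H,d\rangle\le160$. For such an $H$, Markov's inequality shows that the nonempty $S\subseteq H$ with $d(S)\le320|S|$ have total $g$-weight at least $t_H/2\ge1/4$. Therefore
\[
Y=\sum_{S\ne\emptyset}g(S)\,2^{9(320|S|-d(S))}
\]
has $\E Y\ge1/8$. But \eqref{e:delay} gives
\[
\E Y\le\sum_{S\ne\emptyset}g(S)(2^{2889}p)^{|S|}=\sum_{S\ne\emptyset}g(S)(Q/8)^{|S|}\le\frac1{16}\,,
\]
a contradiction. So alternative (ii) holds, and $q_\Gamma(\cF)\ge2^{-3092}Q$.\qed

\subsection{The reduction lemma}

From now on an increasing family may be empty or contain $\emptyset$. For $S\subseteq X$ let
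\[
\cF/S=\{T\subseteq X:T\cup S\in\cF\}\,.
\]
This family is increasing, it grows with $S$, and $(\cF/S)/S'=\cF/(S\cup S')$.

For $q>0$ and an integer $m\ge4$, we define when $\cF$ is \emph{$(q,m)$-rich}. The definition is by induction on the number of halvings needed to bring $q|X|$ below $1/2$.
\begin{itemize}
\item If $q|X|<1/2$, it means that $\emptyset\in\cF$.
\item Otherwise, it means that there is a $(1+1/m)q$-spread random set $A$ such that, almost surely, $|A|\le2^m$ and $\cF/A$ is $(q/2,2m)$-rich.
\end{itemize}
We refer to this induction as ``induction on $q$''. It shows at once that a family containing $\emptyset$ is rich, that a rich family is nonempty, and that an increasing family containing a rich one is rich.

\begin{lemma}\label{lem:reduce}
Let $\cF$ be $(q,m)$-rich, and let $W$ be distributed as $X_\rho$ with $\rho=2^{13}q$.
\begin{enumerate}[\upshape(a)]
\item If $m\ge5$, then $\cF/W$ is $(q,m-1)$-rich with probability at least $1-2^{-2^m}$.
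\item If $m=4$, then $\cF/W$ is $(q/2,8)$-rich with probability at least $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $q|X|<1/2$ or $\rho\ge1$, then $\emptyset\in\cF/W$ and there is nothing to prove. Otherwise let $A$ witness richness and be independent of $W$, and let $\nu$ be its law. Note that $A$ is $2q$-spread and $2q/\rho=2^{-12}$. Put
\[
\mathcal{Z}(Y)=\sum_B\nu(B)\rho^{-|B|}\mathbf{1}\{B\subseteq Y\}\,.
\]

For (b), we have $\E\mathcal{Z}(W)=1$. With $A'$ an independent copy of $A$,
\[
\E\mathcal{Z}(W)^2=\E\rho^{-|A\cap A'|}\le\E\sum_{T\subseteq A'}(2q/\rho)^{|T|}\le(1+2^{-12})^{16}\le2\,.
\]
So with probability at least $1/2$ the set $W$ contains some $B$ with $\nu(B)>0$. Then $\cF/W\supseteq\cF/B$ is $(q/2,8)$-rich.

We prove (a) by induction on $q$. Write $\ell=2^m\ge32$. For $B$ with $\nu(B)>0$, let $E_B$ be the event that $\cF/(B\cup W)$ is not $(q/2,2m-2)$-rich. It depends only on $W\setminus B$. The set $W$ stochastically dominates the union of two independent copies of $X_{\rho/2}$. Two applications of the induction hypothesis, starting from $\cF/B$, therefore give
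\[
\PP(E_B)\le2\cdot2^{-\ell^2/2}\le2^{-6\ell}\,.
\]

Let $Y=W\cup A$. Given $(W,A)$, choose $\boldsymbol B=B$ with probability $\nu(B)\rho^{-|B|}\mathbf{1}\{B\subseteq Y\}/\mathcal{Z}(Y)$. Then $\boldsymbol B\setminus W\subseteq A$. Say that the choice \emph{fails} if $|\boldsymbol B\setminus W|>\ell/2$ or $E_{\boldsymbol B}$ occurs.

The law of $Y$ has density $\mathcal{Z}$ with respect to the law of $W$, so $\PP(\mathcal{Z}(Y)\le2^{-2\ell})\le2^{-2\ell}$. On the complementary event we bound $1/\mathcal{Z}(Y)$ by $2^{2\ell}$ and sum over the values $T$ of $B\setminus W$. The event $B\setminus W=T$ has probability at most $\rho^{|B|-|T|}$ and is independent of $E_B$. Given this event, $B\subseteq Y$ means $T\subseteq A$. Hence
\[
\PP(\text{failure})\le2^{-2\ell}+2^{2\ell}\sum_B\nu(B)\sum_{T\subseteq B}\Big(\frac{2q}{\rho}\Big)^{|T|}\Big(\mathbf{1}\{|T|>\ell/2\}+2^{-6\ell}\Big)\le2^{-2\ell}+2^{1-3\ell}\le2^{1-2\ell}\,.
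\]

By Markov's inequality, with probability at least $1-2^{-\ell}$ the set $W$ satisfies $\PP(\text{failure}\mid W)\le2^{1-\ell}\le m^{-2}$. Fix such a $W$, and let $A^*$ have the law of $\boldsymbol B\setminus W$ given $W$ and no failure. Then $|A^*|\le2^{m-1}$, and $(\cF/W)/A^*$ is $(q/2,2m-2)$-rich. Finally, $\boldsymbol B\setminus W\subseteq A$ and $A$ is independent of $W$, so $A^*$ is spread with parameter
\[
\frac{(1+1/m)q}{1-m^{-2}}=\Big(1+\frac1{m-1}\Big)q\,.
\]
Thus $A^*$ witnesses that $\cF/W$ is $(q,m-1)$-rich.
\end{proof}

\begin{lemma}\label{lem:contain}
If $m\ge8$ and $\cF$ is $(q,m)$-rich, then $\PP(X_{2^{17}qm}\in\cF)\ge1-2^{-m}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:reduce} along the sequence of parameters
\[
(q,m),\ (q,m-1),\ \dots,\ (q,4),\quad(q/2,8),\ \dots,\ (q/2,4),\quad(q/4,8),\ \dots,
\]
stopping when the first parameter is below $1/(2|X|)$. If every step succeeds and $W$ is the union of all the samples, then $\emptyset\in\cF/W$, that is, $W\in\cF$.

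At the step that starts from $(2^{-i}q,t)$, one sample of density $2^{13-i}q$ fails with probability at most $2^{-2^{t-4}}$. Use the union of $\lceil(m+i+t)2^{4-t}\rceil$ fresh independent samples. It succeeds if any one of them does, so it fails with probability at most $2^{-m-i-t}$. These probabilities sum to less than $2^{-m}$. For a given $i$ there are at most $m$ steps, and hence at most $3m+2i+10$ samples. The total density is at most $2^{13}q\sum_{i\ge0}2^{-i}(3m+2i+10)\le2^{17}qm$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:general}(b)}

Let $K\ge1$ be the constant of Theorem~\ref{thm:general}(a). For $s\ge1$ put
\[
\psi_{q,m}(s)=\frac{(1-1/m)\,qm}{8K\max\{m/2,\log s\}}\le\frac{q}{4K}\,.
\]

\begin{lemma}\label{lem:cover}
Let $m\ge8$. If a $\Gamma$-invariant increasing family $\cF$ is not $(q,m)$-rich, then it has a $\Gamma$-invariant cover $\cG$ with $\sum_{S\in\cG}\psi_{q,m}(|S|)^{|S|}\le1/2$.
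\end{lemma}

\begin{proof}
We use induction on $q$, for all groups at once. If $q|X|<1/2$, then $\emptyset\notin\cF$ and the singletons form a suitable cover. Otherwise consider the invariant family
\[
\cK=\{A\subseteq X:|A|\le2^m,\ \cF/A\text{ is $(q/2,2m)$-rich}\}\,.
\]
It supports no $q$-spread probability measure. By linear programming duality, it has a fractional cover that vanishes on $\emptyset$ and has cost less than $1$ at $q$. This cover has cost at most $1/2$ at $q/2$. Apply Theorem~\ref{thm:general}(a) to the increasing family generated by $\cK$, and halve the density once more. We obtain an invariant cover $\cG_1$ of $\cK$ of cost at most $1/4$ at $q/(4K)$. If $\cK$ is empty, take $\cG_1=\emptyset$.

For each $A\notin\cK$ with $|A|\le2^m$, the induction hypothesis gives a cover $\cG_A$ of $\cF/A$, invariant under the stabilizer of $A$, with
\begin{equation}\label{e:pieces}
\sum_{U\in\cG_A}\psi_{q/2,2m}(|U|)^{|U|}\le\frac12\,.
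\end{equation}
Since $T\in\cF/A$ implies $T\setminus A\in\cF/A$, we may discard the members of $\cG_A$ that meet $A$. Choose these covers equivariantly.

Start from $A=\emptyset$. As long as $A\notin\cK$ and $|A|\le2^m$, replace $A$ by $A\cup U$ for some $U\in\cG_A$. Let $\cG_2$ be the invariant family of all sets of size greater than $2^m$ that can be produced in this way. If $H\in\cF$, then $H\in\cF/A$ for every $A$, so the process can be run inside $H$. It ends in $\cK$ or in $\cG_2$. Hence $\cG_1\cup\cG_2$ covers $\cF$.

Let $S\in\cG_2$ be produced from the disjoint pieces $U_1,\dots,U_t$. We have $\log|S|\ge\max\{m,\log|U_j|\}$ and $1-\frac1m\le(1-\frac1{2m})^2$. So $\psi_{q,m}(|S|)\le(1-\frac1{2m})\psi_{q/2,2m}(|U_j|)$ for each $j$. As $(1-\frac1{2m})^{2^m}\le1/4$, this gives
\[
\psi_{q,m}(|S|)^{|S|}\le\frac14\prod_{j=1}^t\psi_{q/2,2m}(|U_j|)^{|U_j|}\,.
\]
By \eqref{e:pieces}, the products sum to at most $2^{-t}$ over all runs with $t$ pieces, and $t\ge1$. So $\cG_2$ contributes at most $1/4$ to the sum in the lemma, as does $\cG_1$.
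\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}(b)]
Take $m=\lceil8\log(1/\epsilon)\rceil\ge8$ and $q=50Kp/m$. For $s\ge1$ we have $\max\{m/2,\log s\}\le5\log(s/\epsilon)$, and so $\psi_{q,m}(s)\ge p/\log(s/\epsilon)$. By the hypothesis and Lemma~\ref{lem:cover}, the family $\cF$ is $(q,m)$-rich. Lemma~\ref{lem:contain} now gives $\PP(X_{Lp}\in\cF)\ge1-2^{-m}\ge1-\epsilon$ with $L=50\cdot2^{17}K$.
\end{proof}

\end{document}
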